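# Sets with small sumset: the sharp counting threshold and the exact typical structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $k$-sets $A\subset[n]$ with $|A+A|\le m=\lambda k$, throughout the range of the conjecture of Alon, Balogh, Morris and Samotij. We show that the conjectured bound $2^{o(k)}\binom{m/2}{k}$ on their number holds if and only if $\lambda\log(2+n/k^2)\le(1+o(1))k$. Below this threshold their number is $e^{\Theta(\lambda)}\frac{n^2}{m}\binom{m/2}{k}$, up to a constant factor. For $3\le\lambda\le ck/\log n$, a typical such set lies entirely in an arithmetic progression of length $m/2+O(\lambda^2\log\lambda)$, and this error term is best possible. This proves a conjecture of Nenadov and Verlinde and answers two questions of Campos, Collares, Morris, Morrison and Souza.

## 1. Introduction

Let
$$\mathcal F=\mathcal F(n,k,m)=\{A\subset[n]:|A|=k,\ |A+A|\le m\},\qquad N=|\mathcal F|,\qquad \lambda=m/k,\qquad \ell=\lceil m/2\rceil .$$
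Write $\operatorname{len}(A)$ for the length of the shortest arithmetic progression containing $A$. Every $k$-subset of a progression of length $\ell$ in $[n]$ belongs to $\mathcal F$. The basic question is when these examples account for essentially all of $\mathcal F$.

**Counting.** The problem goes back to Green's work on random Cayley graphs [G]. Alon, Balogh, Morris and Samotij [ABMS] conjectured that $N\le 2^{o(k)}\binom{m/2}{k}$ whenever $k/\log n\to\infty$ and $m=o(k^2)$. Morris observed that this can fail when $\lambda\gg k/\log n$ (see [C]). The bound was proved:

- for bounded $\lambda$, by Green and Morris [GM];
- for $\lambda=o(k/\log^3n)$, by Campos [C];
- for $\lambda=o(k/\log^2n)$, by Liu, Mattos and Szabó [LMS].

Campos, Dahia and Marciano [CDM] determined $N$ up to a factor $2^{o(k)}$ for all $n\ge4m$ when $\lambda\le k^\alpha$, where $\alpha>0$ is a small constant. According to [NV], further progress on the conjecture has been announced by Alon and Pham.

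**Structure.** Following Mazur [M] and Campos [C], it was shown in [LMS] that for $\lambda=o(k/\log^2n)$, all but $o(k)$ elements of a typical $A\in\mathcal F$ lie in a progression of length $(1+o(1))m/2$. Containment of the whole set was known only for much smaller $\lambda$.

For fixed $\lambda\ge3$ and $k\ge\log^4n$, Campos, Collares, Morris, Morrison and Souza [CCMMS] proved that
$$\operatorname{len}(A)\le m/2+O(\lambda^2\log(1/\varepsilon)+\lambda^{32})$$
with probability $1-\varepsilon$. For large $\lambda$ they placed the ratio of $N$ to $\frac{n^2}{m}\binom{\ell}{k}$ between $e^{c\sqrt\lambda}$ and $e^{\lambda^{O(1)}}$. They asked for the correct power of $\lambda$, and whether $k/\log n\to\infty$ suffices.

Nenadov and Verlinde [NV] proved that typically $\operatorname{len}(A)\le(1+o(1))m/2$ when $8\le\lambda=o(k^{1/4}/\sqrt{\log n})$. They conjectured the same for all integers $\lambda=o(k/\log n)$.

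### Results

Logarithms are natural. Call $(n,k,m)$ *$C$-admissible* if $k\ge C\log n$ and $2k\le m\le\min\{n,k^2/C\}$. Put
$$\Lambda=\log\Big(2+\frac n{k^2}\Big),\qquad \tau=\frac{\lambda\Lambda}{k},$$
$$\varphi(\tau)=\max_{0<x\le1}\big(\log x+\tau(1-x)\big)=\begin{cases}0,&\tau\le1,\\ \tau-1-\log\tau,&\tau\ge1.\end{cases}$$
In the theorems, $A$ is a uniformly random member of $\mathcal F$.

**Theorem 1.** *For every $\delta>0$ there is $C$ such that every $C$-admissible triple satisfies*
$$\Big|\log N-\log\binom\ell k-\varphi(\tau)k\Big|\le\delta(1+\tau)k .$$
*If also $\lambda\ge3$ and $\tau\le1/\delta$, then with probability at least $1-\delta$ all but $\delta k$ elements of $A$ lie in a progression of length $\lceil m/(2\max\{1,\tau\})\rceil$.*

So the bound conjectured in [ABMS] holds exactly when $\tau\le1+o(1)$. In particular it holds when $\lambda\le k/\log n$, and the original conjecture is true when $n=O(k^2)$. The assumption $m\le n$ is harmless here, since $N$ increases with $n$.

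**Theorem 2.** *There is $c>0$, and for every $\varepsilon>0$ there is $C$, such that every $C$-admissible triple with $\lambda\ge3$ and $\tau\le1-\varepsilon$ satisfies*
$$c\,e^{c\lambda}\,\frac{n^2}{m}\binom\ell k\le N\le e^{C\lambda}\,\frac{n^2}{m}\binom\ell k .$$

**Theorem 3.** *There are absolute constants $c,C>0$ such that the following holds. If $3\le\lambda\le ck/\log n$ and $m\le n$, then*
$$\mathbb P\big(\operatorname{len}(A)>m/2+r\big)\le e^{-cr/\lambda^2}+1/n\qquad\text{for all } r\ge C\lambda^2\log\lambda,$$
$$\mathbb P\big(\operatorname{len}(A)\le m/2+c\lambda^2\log\lambda\big)\le C\lambda^{-1/2}.$$

Theorems 2 and 3 answer both questions of [CCMMS]. Theorem 3 implies the conjecture of [NV] (see Section 5.4).

The range in Theorem 3 is optimal up to the constant $c$. Indeed, if $n\ge k^3$ and $\lambda$ is a large constant times $k/\log n$, then Theorem 1 gives $N\gg n^2\binom mk$, so typically $\operatorname{len}(A)>m$.

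**Method.** A spectral bound on the Freiman dimension, combined with sampling, confines most of $A$ to a set of size $O(m)$ at negligible cost (Section 2). An ordering argument shrinks this set to size about $m/2$ (Section 3). Exponential moments control the ends of $A$ (Section 4). A switching argument then removes the last stray elements (Section 5). We do not use hypergraph containers.

**Conventions.** Intervals are intervals of integers. In Sections 2–4 we work along a sequence of $C$-admissible triples with $C\to\infty$, passing to subsequences when convenient. Thus $\log n$, $\Lambda$ and $\lambda$ are all $o(k)$. Implied constants never depend on the sequence.

## 2. A universe of size $O(m)$

Give each set $S$ the *weight* $\lambda^{-|S|}$. Then $\mathcal F$ has total weight $\lambda^{-k}N$, and weights multiply when a set is built from disjoint pieces.

The subsets of a $u$-element set have total weight at most $e^{u/\lambda}$. Those of size at most $s$ have total weight at most $\theta^{-s}e^{\theta u/\lambda}$ for every $0<\theta\le1$, and hence at most
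$$\exp\big(s+s\log(1+u/(\lambda s))\big).\tag{1}$$
We use two consequences repeatedly.

- The subsets of $[n]$ of size at most $s=O(\lambda)$ have total weight at most $e^{s\Lambda+o(k)}$.
- The subsets of size $o(k)$ of a set of size $O(m)$ have total weight $e^{o(k)}$.

The next lemma is a form of Ruzsa's covering argument. A similar statement appears in [LMS].

**Lemma 4.** *Let $A,T,\Sigma\subset\mathbb Z$ be finite, with $T\ne\emptyset$, and let $0<\alpha<1$. There is $Y\subset A$ with $\alpha|T||Y|\le|(A+T)\setminus\Sigma|$ such that, for $\Sigma'=\Sigma\cup(Y+T)$,*
$$A\subset D:=\{a\in\mathbb Z:|(a+T)\setminus\Sigma'|<\alpha|T|\},\qquad |D|\le\frac{|\Sigma'|}{1-\alpha}.$$

*Proof.* Keep adding to $Y$ an element of $A$ that enlarges $\Sigma'$ by at least $\alpha|T|$, for as long as one exists. For the bound on $|D|$, note that each $a\in D$ has more than $(1-\alpha)|T|$ representations in $\Sigma'-T$. ∎

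**Lemma 5 (completion).** *Fix $0<\varepsilon\le1/4$. If $|T|\ge(1-\varepsilon)k$ and $|T+T|\ge xm$, then the sets $A\setminus T$ with $T\subset A\in\mathcal F$ have total weight at most*
$$\exp\big(k\,[\tau(1-x)+O(\sqrt\varepsilon)(1+\tau)]\big).$$

*Proof.* Apply Lemma 4 with $\Sigma=T+T$ and $\alpha=1-\varepsilon$. Then $Y\subset A\setminus T$ has size at most $(1-x+O(\varepsilon))\lambda$. The remaining elements, at most $\varepsilon k$ of them, lie in a set of size at most $m/\varepsilon$ determined by $T$ and $Y$. Apply (1) to both pieces. ∎

A *Freiman homomorphism* on $A$ is a function $f:A\to\mathbb R$ such that $f(a)+f(b)=f(c)+f(d)$ whenever $a+b=c+d$. These functions form a space of dimension $\dim A+1$, where $\dim A$ is the Freiman dimension. Freiman's lemma [TV] states that $|A+A|\ge(d+1)(|A|-d/2)$ for $d=\dim A$. Hence $\dim A+1\le(1+o(1))\lambda$ for $A\in\mathcal F$.

The following counting argument is Green's [G].

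**Lemma 6.** *For $s\ge2$, at most $s^{O(s)}n^{d+1}$ sets $S\subset[n]$ with $|S|\le s$ satisfy $S\subset A'\subset4S-3S$ for some $A'$ with $\dim A'\le d$.*

*Proof.* List $S$ as $x_1,\dots,x_j$. Consider all equations $\sum c_ix_i=0$ that it satisfies with $c_i\in\mathbb Z$, $\sum c_i=0$ and $\sum|c_i|\le28$. Every real solution of this system extends linearly to a well-defined Freiman homomorphism on $A'$. So the solution space has dimension at most $d+1$, and contains at most $n^{d+1}$ points of $[n]^j$. This space is determined by at most $s$ of the $s^{O(1)}$ possible equations. ∎

For $\lambda/k\le\gamma\le1$, let $\mathcal F_\gamma$ consist of those $A\in\mathcal F$ with $|A\cap(A+g)|\le\gamma k$ for all $g\ne0$. Note that $\mathcal F_1=\mathcal F$.

**Lemma 7.** *Fix $0<\varepsilon\le1/20$. Every $A\in\mathcal F_\gamma$ has subsets $X_1,X_2,X_3\subset S\subset A_1\subset A$ with the following properties.*

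1. *$\dim A_1=O_\varepsilon(\gamma\lambda)$.*
2. *$|X_i|=O_\varepsilon(\gamma\lambda+m^{1/3})$, and the $X_i$ determine a set $\Gamma\subset X_2+X_3-X_1$ with $|\Gamma|=O_\varepsilon(m)$ and $|A\cap\Gamma|\ge(1-3\varepsilon)k$.*
3. *$|S|=O_\varepsilon((\gamma\lambda+m^{1/3})\log k)$ and $A_1\subset2S-S$.*

*Proof.* Let $r=\lfloor\varepsilon^2k/\lambda\rfloor$, which tends to infinity. Write $\nu_B(s)$ for the number of ordered pairs in $B$ with sum $s$.

*The set $A_1$.* Start with $B=A$. Repeatedly delete any $y\in B$ such that $\nu_B(y+z)<r$ for more than $\varepsilon|B|$ elements $z\in B$. The quantity $\sum_s\min\{\nu_B(s),r\}$ is initially at most $mr\le\varepsilon^2k^2$, and each deletion lowers it by more than $\varepsilon|B|$. So the process stops at a set $A_1$ of size $k_1\ge(1-2\varepsilon)k$. Put $\nu=\nu_{A_1}$, and call $s$ *popular* if $\nu(s)\ge r$.

*Its dimension.* Define a symmetric stochastic matrix on $A_1$ by
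$$P(y,b)=\frac1{k_1}\sum_{z,c\in A_1:\ y+z=b+c}\frac1{\nu(y+z)} .$$
This operator is familiar from the maximal correlation of sums [DKS]. Let $f$ be a Freiman homomorphism. The average of $f(b)$ over the representations $y+z=b+c$ is $(f(y)+f(z))/2$. Hence $Pf=f/2$ when $f$ has mean zero.

Let $Q$ be the part of $P$ coming from popular sums. The matrix $P-Q$ is symmetric and nonnegative, with row sums at most $\varepsilon$, so its norm is at most $\varepsilon$. Thus $\|Qf\|_2\ge\|f\|_2/3$ on a space of dimension $\dim A_1$.

We have $Q(y,y)\le1/r$. For $b\ne y$ we have $Q(y,b)\le\gamma k/(k_1r)$, because $c-z=y-b$ has at most $\gamma k$ solutions. Therefore
$$\frac{\dim A_1}9\le\sum_{y,b}Q(y,b)^2\le\frac k{r^2}+\frac{\gamma k}r=O_\varepsilon(\gamma\lambda).$$

*The samples.* Let $X_1,X_2,X_3$ be independent $\theta$-random subsets of $A_1$, where $\theta k=K(\gamma\lambda+m^{1/3})$ and $K=K(\varepsilon)$ is large. Fix $y\in A_1$. Choose $\lceil k/2\rceil$ elements $z$ with $y+z$ popular. For each of them choose $r-2$ representations $y+z=b+c$ with $b,c\ne y$.

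Let $Z$ count the chosen triples $(z,b,c)$ that lie in $X_1\times X_2\times X_3$. Then $\mathbb EZ\ge\theta^3kr/3$. Distinct triples share at most one coordinate. Each $z$ occurs in at most $r$ triples, and each $b$ or $c$ in at most $\gamma k$. Hence
$$\frac{\operatorname{Var}Z}{(\mathbb EZ)^2}\le\frac{1+\theta^2r+2\theta^2\gamma k}{\mathbb EZ}\le\frac3{\theta^3kr}+\frac3{\theta k}+\frac{6\gamma}{\theta r}\le\frac\varepsilon{40}.$$

Let $\Gamma$ be the set of integers with at least $\theta^3kr/6$ representations in $X_2+X_3-X_1$. By Chebyshev's inequality, $\mathbb P(y\notin\Gamma)\le\varepsilon/10$. By Markov's inequality, with positive probability $|A_1\setminus\Gamma|\le\varepsilon k$ and $|X_i|\le4\theta k$ for each $i$. In that case $|\Gamma|=O(k^2/r)=O_\varepsilon(m)$.

To obtain $S$, add the samples from $\lceil\log k\rceil$ further independent trials. Each $y\in A_1$ then lies outside $2S-S$ with probability at most $k^{-2}$, and Markov's inequality bounds $|S|$. ∎

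**Corollary 8.** *Fix $0<\varepsilon\le1/20$. There is a family of pairs $(X,\Gamma)$ of disjoint sets, with $|\Gamma|=O_\varepsilon(m)$ and*
$$\sum_{(X,\Gamma)}\lambda^{-|X|}\le\exp\big(O_\varepsilon(\gamma\tau k)+o(k)\big),$$
*such that every $A\in\mathcal F_\gamma$ satisfies $X\subset A$ and $|A\cap\Gamma|\ge(1-4\varepsilon)k$ for some pair.*

*Proof.* If $\gamma\lambda\ge m^{1/3}$, take $X=X_1\cup X_2\cup X_3$, remove $X$ from $\Gamma$, and apply (1).

Otherwise take $X=\emptyset$. Now $|S|=O_\varepsilon(k^{2/3}\log k)$. By Lemma 6 there are at most $e^{o(k)}n^{O_\varepsilon(\gamma\lambda)+1}$ choices for $S$ and the $X_i$. This suffices, since $n\le k^2e^\Lambda$ and $\gamma\lambda\log k=o(k)$. ∎

Take $\gamma=1$ and $\varepsilon=1/20$. Choose $(X,\Gamma)$, then $A\cap\Gamma$, and then complete $A$ using Lemma 5. This gives the crude bound
$$N\le\lambda^ke^{O((1+\tau)k)}.\tag{2}$$

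## 3. Proof of Theorem 1

### 3.1 The lower bound

Clearly $N\ge\binom\ell k$. So suppose that $\tau>1$, which forces $\lambda,\Lambda\to\infty$. We use Morris's construction from [C].

Let $x\le1$ be bounded away from $0$, and put $j=\lfloor(1-x)\lambda\rfloor$. Choose $k-j$ elements of $[xm/2]$ and $j$ elements of $(n/2,n]$. The sumset has size at most $xm+jk\le m$.

The first choice has total weight $(ex/2+o(1))^k$. The second has total weight at least $(n/2\lambda^2)^j\ge e^{j\Lambda}$. Since $\lambda^{-k}\binom\ell k=(e/2+o(1))^k$, we obtain
$$N\ge\binom\ell k\exp\big(k[\log x+\tau(1-x)-o(1)]\big).$$
Now take $x=\max\{1/\tau,\delta/2\}$, where we may assume $\delta<1$.

### 3.2 The upper bound when $\tau=\Omega(\log\lambda)$

In this case $\lambda,\tau\to\infty$. Also $\log k=o(\Lambda)$, since $\Lambda=\tau k/\lambda$.

Apply Lemma 7 with $\gamma=1$ and $\varepsilon=1/20$. Then apply Lemma 4 with $T=A\cap\Gamma$, $\Sigma=\emptyset$ and $\alpha=1/2$. The set $S'=X_1\cup X_2\cup X_3\cup Y$ has size $O(\lambda+m^{1/3})$, and
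$$S'\subset A\subset Y+T-T\subset4S'-3S'.$$
By Lemma 6 and Freiman's lemma, there are at most $e^{(1+o(1))\tau k}$ choices for $(X_1,X_2,X_3,Y)$. The choices of $T\subset\Gamma$ and then of $A\setminus T\subset D$ have total weight $e^{O(k)}$. Hence $N\le\binom\ell ke^{(1+o(1))\tau k}$. This suffices, as $\varphi(\tau)\sim\tau$.

### 3.3 The upper bound when $\tau=o(\log\lambda)$

We first choose $\gamma$. If $\tau\to0$, take $\gamma=1$. Otherwise we may assume that $\tau$ is bounded away from zero, and we take
$$\gamma=\max\Big\{\lambda/k,\ \sqrt{(1+\tau)/\log\lambda}\Big\}=o(1).$$

A set in $\mathcal F\setminus\mathcal F_\gamma$ contains $\lceil\gamma k/2\rceil$ disjoint pairs $\{a,a+g\}$ for some $g>0$. Delete the larger element of each pair, and apply (2) to the smaller set. This gives
$$|\mathcal F\setminus\mathcal F_\gamma|\le n2^k\lambda^{(1-\gamma/2)k}e^{O((1+\tau)k)}\le e^{-\omega(k)}\binom\ell k .$$
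So in both cases it suffices to count $\mathcal F_\gamma$, and $\gamma\tau=o(1+\tau)$.

Fix a small $\varepsilon>0$, and put $\kappa=(\lambda/k)^{1/4}=o(1)$. For $A\in\mathcal F_\gamma$, take $(X,\Gamma)$ from Corollary 8. Let $T=A\cap\Gamma$ and $m'=|T+T|$.

Let $U$ and $V$ consist of the $\lceil\kappa k\rceil$ smallest and the $\lceil\kappa k\rceil$ largest elements of $T$, and let $M=T\setminus(U\cup V)$. The sets $U+M$ and $V+M$ are disjoint, because $u+a<b+v$ for all $u\in U$, $v\in V$ and $a,b\in M$. So one of them has size at most $m'/2$. Apply Lemma 4 to that sumset, with $\alpha=\kappa$ and $\Sigma=\emptyset$. We obtain $Y\subset M$ with $|Y|\le\kappa^2k$, and a set
$$D\supset M\qquad\text{with}\qquad|D|\le\frac{m'}{2(1-\kappa)}.$$

For use in Section 3.4, also choose $W\subset T$ of size $o(k)$ such that all but $o(k^2)$ pairs of $T$ have their sum in $W+W$. A $\kappa$-random subset works. Indeed, at most $\kappa^{-3}m=\kappa k^2$ pairs have a sum with fewer than $\kappa^{-3}$ representations, and every other sum is missed with probability $o(1)$.

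Call $(X,\Gamma,U,V,Y,W,D,m')$ the *record* of $A$. Put $F=U\cup V\cup Y\cup W$, and give the record weight $\lambda^{-|X|-|F|}$. By Corollary 8 and (1), the records have total weight at most $e^{o((1+\tau)k)}$. Set
$$x=m'/m,\qquad y=2(1-\kappa)|D|/m,$$
so that $0<y\le x\le1$.

Given the record, we choose $T'=T\setminus F\subset D$. Its size $j$ lies between $(1-5\varepsilon)k$ and $k$. We have
$$\binom{|D|}j\le y^je^{o(k)}\binom\ell j,\qquad \lambda^{k-j}\binom\ell j\le2^{k-j}\binom kj\binom\ell k .$$
The second inequality follows from $\binom\ell j\binom{\ell-j}{k-j}=\binom\ell k\binom kj$.

Finally, complete $X\cup T$ using Lemma 5. It follows that the number of sets with given values of $x$ and $y$ is at most
$$\binom\ell k\exp\big(k\,[(1-5\varepsilon)\log y+\tau(1-x)+O(\sqrt\varepsilon)(1+\tau)]\big).\tag{3}$$
There are $O(m^2)$ pairs $(x,y)$, and the bracket is at most $\varphi(\tau)+O(\sqrt\varepsilon)(1+\tau)$. This proves the counting statement of Theorem 1.

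### 3.4 Stability

We use the following consequence of a theorem of Mazur [M].

**Fact** [C, Corollary 3.5]. *Let $0<\xi<2^{-10}$, and let $\Sigma,D\subset\mathbb Z$ satisfy $|\Sigma|\le m'$ and $(1-\xi)m'/2\le|D|\le(1+2\xi)m'/2$. Then either at least $4\xi^2m'^2$ pairs of $D$ have their sum outside $\Sigma$, or some progression of length at most $m'/2+32\xi m'$ contains all but $8\xi m'$ points of $D$.*

**Proposition 9.** *Suppose that $\lambda\ge3$ and that $\tau$ is bounded. Put $x^*=\min\{1,1/\tau\}$, $\ell^*=\lceil x^*m/2\rceil$ and $p=k/\ell^*$. Fix $a>0$. Let $\mathcal B$ be a family of subsets of $[\ell^*]$, closed under taking subsets, to which a $p$-random subset belongs with probability at most $e^{-ak}$. Then with probability $1-e^{-\Omega(k)}$ there is a progression $P$ of length $\ell^*$ such that $A\cap P\notin\mathcal B$, where $P$ is identified with $[\ell^*]$.*

*Proof.* Choose $\zeta$ small in terms of $a$. Then choose $\varepsilon$ small in terms of $\zeta$ and the bound on $\tau$.

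On $0<y\le x\le1$, the function $\log y+\tau(1-x)$ attains its maximum $\varphi(\tau)$ only at $x=y=x^*$. By (3) and Section 3.1, we may therefore discard all records except those with $x,y=(1\pm\zeta)x^*$.

For the remaining records, (3) is at most $e^{O(\sqrt\varepsilon)k}N$. So it suffices to show that, for each such record and each $j$, only an $e^{-ck}$ fraction of the $j$-subsets $T'\subset D$ can arise from a set $A$ violating the conclusion. Here $c>0$ must not depend on $\varepsilon$. Apply the Fact with $\Sigma=W+W$ and $\xi=3\zeta$.

In the first case, a random $j$-subset of $D$ has $\Omega(\zeta^2k^2)$ pairs with sum outside $\Sigma$ in expectation. Exchanging one element changes this number by at most $2k$. Our set $T'$ has only $o(k^2)$ such pairs, so the bounded differences inequality gives the claim.

In the second case there is a progression $P$ of length $\ell^*$ with $|D\triangle P|=O(\zeta)\ell^*$. If $A$ violates the conclusion, then $T'\cap P\in\mathcal B$. Considering a $p$-random subset of $D\cup P$, we see that the number of such $T'$ is at most
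$$e^{-ak}p^{-j}(1-p)^{j-|D\cup P|}\le e^{-ak+O(\zeta)k}\binom{|D|}j .$$
The last step is Stirling's formula, using $p\le2/3$. ∎

Taking $\mathcal B$ to be the sets of size less than $(1-\delta)k$ completes the proof of Theorem 1.

## 4. Proof of Theorem 2

From now on $\lambda\ge3$ and $\tau\le1-10\sigma$, where $0<\sigma<1/10$ is fixed. Letters used for auxiliary sets above are now reused. Put
$$p=k/\ell\le2/3,\qquad z=\frac p{1-p},\qquad\beta=-\tfrac12\log(1-p),\qquad t=\lceil K_1\lambda\rceil .$$
The numbers $p,z,\beta$ are all $\Theta(1/\lambda)$, and $\beta\ge(1-o(1))/\lambda$. We choose large absolute constants $K_0\ll K_1$, and then a small constant $\eta$ depending on them and on $\sigma$. Constants in $O(\eta)$ are absolute.

### 4.1 Sumsets of random sets

Let $B$ be a $\pi$-random subset of $[w]$, where $\pi=(1+O(\eta))p$. We use two standard inequalities.

- *Finner's inequality* [F]. If $f_y\ge0$ are functions of independent variables, and each variable affects at most $j$ of them, then $\mathbb E\prod f_y\le\prod(\mathbb Ef_y^{\,j})^{1/j}$.
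- *Janson's inequality* [JLR]. The probability that $B$ spans no edge of a given graph is at most $\exp(-\mu^2/2\bar\Delta)$. Here $\mu$ is the expected number of edges spanned, and $\bar\Delta$ is the expected number of ordered pairs of equal or intersecting edges spanned.

As in [GM, CCMMS, NV], we treat missing sums near the ends separately from those in the middle. Let $H_X=|[X,2w+2-X]\setminus(B+B)|$.

**Lemma 10.** *For $X\ge6$, $s>0$ and $h=\lceil\lambda\rceil$,*
$$\mathbb P(H_X\ge s+h)\le\big(C\lambda^2e^{-cX/\lambda^2}/s\big)^h .$$

*Proof.* Put $d(y)=\min\{y,2w+2-y\}$. Fix $h$ distinct values $y$, and join two points of $[w]$ if their sum is one of these values. This graph has at least $\sum d(y)/3$ edges and maximum degree at most $h$. So $\bar\Delta\le(1+2h\pi)\mu=O(\mu)$, and all $h$ values are missed with probability at most $\prod e^{-cd(y)/\lambda^2}$.

Hence the $h$th factorial moment of $H_X$ is at most $(C\lambda^2e^{-cX/\lambda^2})^h$. Apply Markov's inequality. ∎

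For $u\in\mathbb Q\setminus[w]$, let $\rho(u)$ be the number of $x\in[w]$ with $u+x\notin[2,2w]$. Explicitly,
$$\rho(u)=\begin{cases}\min\{w,1-u\},&u\in\mathbb Z,\ u\le0,\\ \min\{w,u-w\},&u\in\mathbb Z,\ u>w,\\ w,&u\notin\mathbb Z.\end{cases}$$
Each value less than $w$ is taken at most twice. For a finite set $E\subset\mathbb Q\setminus[w]$, put $Z(E)=|(E+B)\setminus[2,2w]|$. Let $\psi(s)=(1-e^{-s})/s$.

**Lemma 11.** *If $|E|=j\ge1$ and $a>0$, then*
$$\mathbb Ee^{-aZ(E)}\le\exp\Big(-\psi(aj)\,\psi(\pi j)\,a\pi\sum_{u\in E}\rho(u)\Big).$$

*Proof.* Each element of $[w]$ affects at most $j$ sums. So Finner's inequality bounds the left side by $\exp(-\psi(aj)\,a\,\mathbb EZ(E))$. A point with $i\le j$ representations in $E+[w]$ lies in $E+B$ with probability at least $1-e^{-\pi i}\ge\psi(\pi j)\pi i$. Sum this over the points outside $[2,2w]$. ∎

### 4.2 Normal forms

A *normal form* of $A\in\mathcal F$ is a representation $A=a+d\cdot A^*$, with integers $a$ and $d\ge1$. Here $A^*=B\cup E$, with $B\subset[w]$ and $E\subset\mathbb Q\setminus[w]$, and we require the following.

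- **(N1)** $|w-\ell|\le3\eta\ell$.
- **(N2)** $E$ consists of a set $U$ of $t$ integers in $[-2\eta\ell,0]$ containing $0$, a set $V$ of $t$ integers in $[w+1,w+1+2\eta\ell]$ containing $w+1$, and at most $\eta\lambda$ other points.
- **(N3)** $|B+B|\ge2w-10\eta\ell$, and $\big||B\cap I|-p|I|\big|\le10\eta k$ for every interval $I\subset[w]$.

**Lemma 12.** *With probability $1-e^{-\Omega(k)}$, the set $A$ has a normal form.*

*Proof.* Take $\delta$ small in terms of $\eta$. Let $\mathcal B$ consist of the sets $T\subset[\ell]$ for which some interval $I\subset[\ell]$ satisfies
$$|T\cap I|<p|I|-\delta k\qquad\text{or}\qquad|(T\cap I)+(T\cap I)|<2|I|-\delta\ell .$$
By Chernoff's bound and Lemma 10 with $X=s=\delta\ell/4$, Proposition 9 applies to $\mathcal B$. Rescale the resulting progression $P$ to $[\ell]$, so that $T=A\cap[\ell]\notin\mathcal B$.

Call an element *near* if it is an integer in $[1-\eta\ell,\ell+\eta\ell]$, and *far* otherwise. We count the sets with at least $j=\lceil\eta^2\lambda\rceil$ far elements.

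There are $e^{o(k)}$ choices for $P$. The choices of a set $O$ of $j$ far elements have total weight at most $e^{\eta^2k+o(k)}$. Since $|T+T|\ge m-\delta\ell$, we must have $|(O+T)\setminus[2,2\ell]|\le\delta\ell$. By Lemma 11 with $w=\ell$ and $a=1/j$, a $p$-random $T$ satisfies this with probability at most
$$\exp(\delta k/\eta^2-\eta k/3).$$

As $(1-\delta)k\le|T|\le k$, the possible sets $T$ therefore have total weight at most $e^{-\eta k/4}\lambda^{-k}\binom\ell k$. By Lemma 5, the completions of $T\cup O$ have total weight $e^{O(\sqrt\delta)k}$. Altogether there are at most $e^{-\Omega(k)}\binom\ell k$ such sets.

For every other set, translate so that the $t$th smallest near element is $0$, and let $w+1$ be the $t$th largest near element. Since $T\notin\mathcal B$ and $t=o(k)$, these two elements lie within $\eta\ell$ of the ends of $P$. Properties (N1)–(N3) now follow from $T\notin\mathcal B$. The upper bound on $|B\cap I|$ follows from the lower bounds for the two complementary intervals. ∎

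Put $H=|[2,2w]\setminus(B+(B\cup E))|$.

**Lemma 13.** *Fix $w$ and $E$ satisfying (N1) and (N2), and let $B$ be $\pi$-random. For $C\lambda^2\le M\le10\eta\ell$ we have $\mathbb P(H\ge M)\le2e^{-1.3\beta M}$. Consequently $\bar H=\min\{H,10\eta\ell\}$ satisfies $\mathbb Ee^{1.2\beta\bar H}\le e^{O(\lambda)}$.*

*Proof.* Put $X=K_0M$. By Lemma 10 with $s=M/20$,
$$\mathbb P(H_X\ge M/10)\le e^{-cK_0M/\lambda}\le e^{-1.3\beta M}.$$

Let $H'$ count the points of $[2,X)$ outside $U+B$, together with the points of $(2w+2-X,2w]$ outside $V+B$. Then $H\le H_X+H'$. Each of these points is missed with probability $(1-\pi)^t\le e^{-1.5\beta t}$. The two ends involve disjoint halves of $[w]$, so each element of $[w]$ affects at most $t$ of the points.

Finner's inequality gives $\mathbb Ee^{1.5\beta H'}\le2^{2X/t}$. Since $K_1\gg K_0$,
$$\mathbb P(H'\ge0.9M)\le e^{2K_0M/t-1.35\beta M}\le e^{-1.3\beta M}.\qquad∎$$

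We shall apply these lemmas to a uniformly random subset of $[w]$ of size $k-|E|$, taking $\pi=(k-|E|)/w$. Two standard comparisons allow this.

- Expectations of nonnegative decreasing functions grow by a factor of at most $2$, because an integer mean of a binomial variable is also its median.
- Probabilities of events depending on at most $w/2$ coordinates grow by a factor $O(1)$, by Stirling's formula.

### 4.3 The main estimate

For a normal form, put $s=2w-m$ and $Z=|(A^*+A^*)\setminus[2,2w]|$. Let $\mathcal E$ be any property of $(w,E,B)$. Write $\mathbb P^*(\mathcal E)$ for its probability when $B$ is uniform of size $k-|E|$, maximised over $w$ and $E$ satisfying (N1) and (N2).

**Proposition 14.** *Summing over all normal forms of members of $\mathcal F$,*
$$\sum e^{\sigma\beta(|s|/2+Z)}\,\mathbf 1_{\mathcal E}\le e^{O_\sigma(\lambda)}\,\frac{n^2}m\binom\ell k\,\mathbb P^*(\mathcal E)^{1/36}.$$

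*Proof.* Given $w$, there are $O(n^2/m)$ choices for $(a,d)$. Each leaves $n$ possible values for the elements of $E$.

Every point probability of $\operatorname{Bin}(w,p)$ is $O(k^{-1/2})$, while $\mathbb P(\operatorname{Bin}(\ell,p)=k)=\Omega(k^{-1/2})$. Hence the number of choices for $B$ is
$$\binom w{k-|E|}\le C\binom\ell kz^{|E|}e^{\beta s}.$$

The condition $|A+A|\le m$ gives $s\le H-Z+1$, and (N3) gives $H=\bar H$. Considering the two signs of $s$ separately, we get
$$s+\sigma|s|+\sigma Z\le1.1\bar H-(1-2\sigma)Z+2 .$$
Let $O=\{u\in E:\rho(u)=w\}$, so that $|O|\le\eta\lambda$. Then
$$(1-2\sigma)Z\ge\sigma Z(E)+(1-3\sigma)Z(O).$$
Since $\sum_we^{-\sigma\beta|s|/2}=O_\sigma(\lambda)$, it remains to bound, for fixed $a,d,w$,
$$\sum_Ez^{|E|}\;\mathbb E\Big[e^{1.1\beta\bar H}\cdot e^{-\sigma\beta Z(E)}\cdot e^{-(1-3\sigma)\beta Z(O)}\cdot\mathbf 1_{\mathcal E}\Big].\tag{4}$$

Apply Hölder's inequality with exponents $12/11,36,36,36$.

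- By Lemma 13, the first factor contributes $e^{O(\lambda)}$.
- By Lemma 11 and $|E|=O(\lambda)$, the second contributes $O(1)\prod_{u\in E}e^{-c\rho(u)/\lambda^2}$, where $c=c(\sigma)>0$.
- For the third, both values of $\psi$ in Lemma 11 are $1-O(\eta)$. So it contributes $O(1)e^{-(1-4\sigma)|O|k/\lambda}$.

Thus (4) is at most
$$e^{O(\lambda)}\,\mathbb P^*(\mathcal E)^{1/36}\exp\Big(2z\sum_{\rho\ge1}e^{-c\rho/\lambda^2}+zn\,e^{-(1-4\sigma)k/\lambda}\Big).$$
The first term in the exponent is $O_\sigma(\lambda)$. Since $n\le k^2e^\Lambda\le k^2e^{(1-10\sigma)k/\lambda}$, the second is at most $O(\lambda)(k/\lambda)^2e^{-6\sigma k/\lambda}=O(\lambda)$. ∎

Lemma 12 and Proposition 14 give the upper bound in Theorem 2.

**The lower bound.** For $\ell\le\ell'\le0.6m$ there are $\Omega(n^2/m)$ progressions of length $\ell'$ in $[n]$. Consider the $k$-subsets that contain both endpoints. These are distinct for distinct progressions. Taking $\ell'=\ell$ gives $N\ge c\lambda^{-2}\frac{n^2}m\binom\ell k$, which suffices for bounded $\lambda$.

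For large $\lambda$, take $\ell'=\ell+\lfloor\lambda^2/200\rfloor$ and a random such subset $A\subset[\ell']$. Each $y\in[3,\lambda^2/20]$ lies in $A+A$ with probability at most $p^2y/2+2p\le1/4$. So with probability at least $1/2$, at least half of these values are missed, and then $|A+A|\le m$. Finally,
$$\binom{\ell'-2}{k-2}\ge c\lambda^{-2}(\ell'/\ell)^k\binom\ell k\ge e^{c\lambda}\binom\ell k .$$
This proves Theorem 2.

## 5. Proof of Theorem 3

Suppose that $3\le\lambda\le c_0k/\log n$, where $c_0$ is a small absolute constant. Then Section 4 applies with $\sigma=1/20$, and all constants are absolute. Fix a normal form for each set that has one. Proposition 14 and the lower bound on $N$ give
$$\mathbb P(|2w-m|+Z\ge M)\le e^{C\lambda-cM/\lambda},\qquad\mathbb P(\mathcal E)\le e^{C\lambda}\,\mathbb P^*(\mathcal E)^{1/36}.\tag{5}$$

The factor $e^{C\lambda}$ is too large for (5) to rule out a single stray element. We therefore compare sets that have stray elements directly with sets that have none.

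### 5.1 Good sets

Fix $D$ with $K\lambda^2\le D\le\ell/100$, where $K$ is a large constant. Put
$$J=\{u\in E:\rho(u)>D\},\qquad A_0=A^*\setminus J\subset[1-D,w+D].$$

**Lemma 15.** *With probability at least $1-e^{-cD/\lambda}$, the set $A$ has a normal form satisfying $|2w-m|+Z\le D/10$, $H_{\eta\ell}\le2\lambda$ and*
$$|A^*+A^*|-|A_0+A_0|\ge\Delta:=\frac c\lambda\sum_{u\in J}\rho(u).$$

We call such sets *good*.

*Proof.* The first inequality follows from (5). The second fails with probability $e^{-\Omega(k)}$ by (5) and Lemma 10, since $k/\lambda\ge c_0^{-1}\log n$.

For the third, let $u\in J$, and suppose first that $u$ is not an integer greater than $w$. Put $\rho'=\min\{\rho(u),\lfloor w/2\rfloor\}$, so that $\rho'\ge D$. Call $x\in[\rho']$ *fresh for $u$* if
$$u+x\notin E+\big(E\cup(B\cap[x-1])\big).$$
For each $x\in[\rho']$ we have $u+x\notin[2,2w]$. So at most $Z\le\rho'/10$ values of $x$ are not fresh.

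Reveal a $\pi$-random set $B$ in increasing order. Whether $x$ is fresh is known before $x$ is examined. By Chernoff's bound, the probability that at least $\rho'/2$ values are fresh but fewer than $\pi\rho'/4$ of them lie in $B$ is at most $e^{-cD/\lambda}$. This event depends on at most $w/2$ coordinates.

For integers $u>w$ use the mirror image of this definition. By (5) and a union bound over $J$, we may assume that every $u\in J$ has at least $c\rho(u)/\lambda$ fresh values $x\in B$.

The corresponding sums $u+x$ are distinct. For two pairs of the same type this follows from freshness. Pairs of the mirrored type give integers above $2w$, and the other pairs do not.

None of these sums lies in $A_0+A_0$. By symmetry, consider the unmirrored type, and suppose that $u+x=u'+x'$ with $u',x'\in A_0$. Then $u$ is an integer, so $u\le0$. The sum lies outside $[2,2w]$, so we may assume that $u'\in E\setminus J$. Freshness forces $x'\in B$ and $x'\ge x$. Then $u'\le u$, so $\rho(u')\ge\rho(u)>D$, a contradiction. ∎

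### 5.2 Frames and the upper bound

Let $A$ be good. Let $L$ and $R$ consist of the $\lfloor k/10\rfloor$ smallest and the $\lfloor k/10\rfloor$ largest elements of $A_0$, and put $k_0=k-2\lfloor k/10\rfloor$. By (N3),
$$\max L=(0.1+O(\eta))\ell,\qquad\min R=(0.9+O(\eta))\ell .$$

The *frame* $\omega$ of $A$ is the pair $(L,R)$, each taken up to translation. An *$\omega$-set with gap $g$* consists of a copy of $L$, followed by $g$ integer positions filled arbitrarily, followed by a copy of $R$.

In an $\omega$-set $A'$, the sums up to $\min L+\max L$ involve only $L$, and the sums from $\min R+\max R$ onwards involve only $R$. Counting every integer in between as a sum, we obtain
$$|A'+A'|\le2g+f(\omega),\tag{6}$$
where $f(\omega)$ depends only on the frame. Put $g^*=g^*(\omega)=\lfloor(m-f(\omega))/2\rfloor$.

For $A_0$ itself, (6) overcounts by at most $H_{\eta\ell}\le2\lambda$. So the gap $g$ of $A_0$ satisfies
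$$g\le g^*+\lambda+1-\Delta/2 .\tag{7}$$
Also $g^*\le g+O(\eta)\ell$, by (6) and (N3). Hence $g$ and $g^*$ are both $(0.8+O(\eta))\ell$. In this range, for $i=k_0-O(\lambda)$,
$$\binom{g-1}i=e^{-\Theta(1/\lambda)}\binom gi,\qquad\binom g{i-1}=\Theta(1/\lambda)\binom gi .\tag{8}$$

Let
$$Q=\frac{n^2}m\sum_\omega\binom{g^*(\omega)}{k_0},$$
where the sum is over the frames of good sets. Every $\omega$-set of size $k$ with gap $g^*$ has sumset of size at most $m$. Its diameter is at most $0.6m$, so it has $\Omega(n^2/m)$ images in $[n]$ under maps $x\mapsto a+dx$ with $d\ge1$.

All these images are distinct. Indeed, $L+L$ contains all but $2\lambda$ points of $[\eta\ell,\ell/20]$, so the differences of $L$ have greatest common divisor $1$. An image therefore determines $d$, and then the frame and the filling. Thus
$$N\ge cQ .\tag{9}$$

Now suppose that $D\ge K\lambda^2\log\lambda$. We count the good sets with $J\ne\emptyset$ by choosing, in order:

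1. the frame and the gap $g$;
2. the elements of $L$ and $R$ that equal $0$ and $w+1$, in $O(\lambda^2)$ ways;
3. the pair $(a,d)$, in $O(n^2/m)$ ways;
4. the set $J$;
5. the $k_0-|J|$ points in the gap.

By (7) and (8), the number of choices in the last step is at most
$$C\binom{g^*}{k_0}e^{-c(g^*-g)/\lambda}\prod_{u\in J}\frac C\lambda e^{-c\rho(u)/\lambda^2}.$$
The sum of the product over nonempty $J$ is at most $e^S-1$, where
$$S\le C\lambda e^{-cD/\lambda^2}+Cne^{-cw/\lambda^2}\le e^{-cD/(2\lambda^2)}+n^{-10}.$$
Summing over $g\le g^*+\lambda+1$ costs a further factor $O(\lambda)$. By (9),
$$\mathbb P(A\text{ is good and }J\ne\emptyset)\le C\lambda^3S\le e^{-c'D/\lambda^2}+n^{-5}.$$

A good set with $J=\emptyset$ has $\operatorname{len}(A)\le w+2D\le m/2+3D$. Take $D=\min\{r/3,\ell/100\}$. If $D=\ell/100$, then $e^{-c'D/\lambda^2}\le n^{-2}$. Together with Lemma 15, this proves the first inequality of Theorem 3.

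### 5.3 The lower bound

We may assume that $\lambda$ is large. Put $D=\lceil c_1\lambda^2\log\lambda\rceil$, where $c_1$ is a small constant, so that $K\lambda^2\le D\le\eta\ell$. Put $X=\min\{\lambda^3,\eta\ell\}$.

By (5), Lemmas 10, 13 and 15, and Chernoff's bound, with probability at least $1-e^{-c\lambda}$ the set $A$ is good and also satisfies:

- $H\le D$ and $H_X\le2\lambda$;
- every interval of length $D$ in $[X+4D]$ contains at most $2pD$ points of $B$.

Suppose that such a set has $J\ne\emptyset$. Any progression containing $A^*$ contains $L$, so its common difference is $1/i$ for some positive integer $i$. If $i\ge2$, its length is at least $2w$. If $i=1$, its length is at least $w+D$. In both cases $\operatorname{len}(A)\ge m/2+D/2$.

So it suffices to show that the family $\mathcal G$ of such sets with $J=\emptyset$ satisfies $|\mathcal G|\le C\lambda^{-1/2}N$. Define $Q'$ like $Q$, summing only over the frames of members of $\mathcal G$. By (7) and (8),
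$$|\mathcal G|\le C\lambda Q'.$$

For each of these frames fix one member of $\mathcal G$, and place $L$ as in its normal form. Add an integer $u\in[-3D,-2D)$ to an arbitrary $\omega$-set $A'$. Apart from $2u$, the only sums not already counted in (6) have the form $y=u+x$, with $x\in A'$, $y\le\min L+\max L$ and $y\notin L+L$. They are of three kinds.

- If $y\le1$, then $x\le3D+1$. There are $O(D/\lambda)$ such sums.
- If $y\ge X$, then $y$ is counted by $H_X$. There are at most $2\lambda$ such sums.
- If $2\le y<X$, then $y$ is counted by $H$, and $x\in B\cap(y+2D,y+3D]$. Over all $u$ there are at most $2pD^2$ such pairs $(u,x)$.

Hence there are at least $D/2$ values of $u$ that create at most $b=O(D/\lambda)$ extra sums, whatever the gap and its filling.

For each such $u$, take any gap in $[g^*-b-\lambda,\,g^*-b]$ and place $k_0-1$ points in it. The resulting $k$-set has sumset of size at most $m$. Its $\Omega(n^2/m)$ images in $[n]$ again determine all the choices made, since $u$ is the least element. By (8),
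$$N\ge c\,D\cdot\lambda\cdot\frac1\lambda\,e^{-Cb/\lambda}\,Q'\ge cD\lambda^{-O(c_1)}Q'\ge c\lambda^{3/2}Q'.$$
So $|\mathcal G|\le C\lambda^{-1/2}N$, which completes the proof of Theorem 3. ∎

### 5.4 The Nenadov–Verlinde conjecture

Let $\lambda=o(k/\log n)$ be an integer. The case $\lambda=2$ follows from Freiman's $3k-4$ theorem [TV], which gives $\operatorname{len}(A)\le k+1$. For $\lambda\ge3$ and $m\le n$, apply Theorem 3 with $r=C\lambda^2\log n=o(m)$.

It remains to treat $n<m$. Fix $\varepsilon>0$. If $n\le(1/2+\varepsilon)m$, then trivially $\operatorname{len}(A)\le(1/2+\varepsilon)m$.

Otherwise, compare with $\mathcal F(m,k,m)$. Almost all of its members satisfy $m/4\le\operatorname{len}(A)\le(1+\varepsilon)m/2$. The upper bound is the case just proved, and the lower bound holds because $m^2\binom{\lfloor m/4\rfloor}k=o\big(\binom\ell k\big)$.

Each affine equivalence class of such sets has $O(m)$ members in $[m]$ and at least $\varepsilon m/2$ members in $[n]$. So $\mathcal F(n,k,m)$ makes up an $\Omega(\varepsilon)$ proportion of $\mathcal F(m,k,m)$. Hence almost all of its members also satisfy $\operatorname{len}(A)\le(1+\varepsilon)m/2$. ∎
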